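\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Lema}[Teo]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Obs}[Teo]{Remark}
\newtheorem{Pro}[Teo]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lra}{\Longrightarrow}
\newcommand{\VR}{\mathcal{O}}
\newcommand{\PI}{\mathfrak{p}}
\newcommand{\MI}{\mathfrak{m}}
\newcommand{\QI}{\mathfrak{q}}
\newcommand{\NI}{\mathfrak{n}}
\newcommand{\SI}{\mathfrak{s}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\QF}{Quot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Elimination of ramification and local uniformization}
\author{Claude}
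\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over an infinite perfect field and up to any given dimension, local uniformization with monomialization is equivalent to elimination of ramification by transcendence bases which account for the value group and the residue field. It is even enough to eliminate the defect. For valuations of rational rank one it follows that local uniformization implies its own embedded version. The main step uniformizes valuation-algebraic extensions $E(x)|E$ of rank one, with no hypothesis on the defect of $E$, from valuations of smaller codimension. Unconditionally and in every characteristic, we obtain embedded local uniformization for all valuations of rational rank one on smooth fourfolds over an infinite field, and an analogue in mixed characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Take a valued function field $(F|K,v)$ with $v$ trivial on $K$. It admits \textbf{local uniformization} if every finite subset of its valuation ring $\VR_F$ lies in a regular local ring of a model of $F|K$ dominated by $v$. Zariski proved in \cite{Z} that this always holds in characteristic zero. In positive characteristic it is known in dimension at most three \cite{CP}, for Abhyankar valuations with separable residue field extension \cite{KK1}, and after a finite extension of $F$ \cite{KK2}, \cite{Tem}.

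We say that $(F|K,v)$ admits \textbf{elimination of ramification}, or is \textbf{inertially generated}, if $F$ lies in the absolute inertia field $K(T)^i$ for some transcendence basis $T$. This is necessary for $v$ to be centered at a smooth point (Theorem 1.6 of \cite{KK2}). In the other direction, Kuhlmann and Novacoski used henselian elements to show that local uniformization passes from $K(T)$ to $F$ (Theorem 1.9 of \cite{KN}). But local uniformization for $K(T)$ is itself an open problem. It is closely tied to embedded local uniformization on smooth varieties, whose absence in dimension four is singled out in \cite{CM} as the reason why the proofs for threefolds go no further. So the following question, a form of which was raised by Kuhlmann in \cite{K1}, has remained open.

\begin{Pro}\label{problem}
Does elimination of ramification imply local uniformization?
\end{Pro}

We show that it does, provided that it is available for all valuations up to the given dimension and that the transcendence bases account for the value group and the residue field. Most of our arguments work in the following situation, in which we call $(F,v)$ a \textbf{valued function field over $S$}:
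\begin{equation}\label{sit}
\left\{\begin{array}{ll}
S & \mbox{an excellent ring all of whose residue fields are infinite,}\\
(F,v) & \mbox{a valued field with a homomorphism $S\to\VR_F$,}\\
F & \mbox{finitely generated as a field over the image of $S$.}
\end{array}\right.
\end{equation}
An \textbf{affine ring} of $F$ is a finitely generated $S$-subalgebra with quotient field $F$. It need not lie in $\VR_F$. A \textbf{local model} is the localization of an affine ring $B\subseteq\VR_F$ at the center of $v$. The least dimension of a local model is the \textbf{codimension} $\codim v$. If $S=K$ is a field, then $\codim v=\trdeg F|K-\trdeg Fv|K$.

A \textbf{regular pair} $(R,\by)$ consists of a regular local model $R$ and a part $\by=(y_1,\ldots,y_r)$ of a regular system of parameters. It is \textbf{adapted} to an affine ring $C$ if $R[1/\by]:=R[1/(y_1\cdots y_r)]$ is a ring of fractions of $C$. We say that $(F,v)$ admits \textbf{monomial uniformization} if every affine ring has an adapted regular pair. This is local uniformization in its embedded form: any finitely many nonzero elements of $\VR_F$ become units times monomials in the parameters of a regular local model (Lemma \ref{mono}).

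A finite extension $(F|L,v)$ is \textbf{defectless} if the henselizations satisfy $[F^h:L^h]=(vF:vL)[Fv:Lv]$. Finite inertial extensions are defectless. Our first theorem allows wild ramification and inseparability as well.

\begin{Teo}\label{main1}
Let $(F|L,v)$ be a finite defectless extension of valued function fields over $S$. If $(L,v)$ admits monomial uniformization, then so does $(F,v)$.
\end{Teo}

An extension $(F|E,v)$ is \textbf{valuation-algebraic} if $vF/vE$ is a torsion group and $Fv|Ev$ is algebraic. The next theorem is the main step.

\begin{Teo}\label{main2}
Let $(E(x)|E,v)$ be a valuation-algebraic extension of valued function fields of rank one over $S$, with $x$ transcendental over $E$. Assume that $(E,v)$ admits monomial uniformization, and that so does $(E(x),w)$ for every extension $w$ of $v|_E$ whose residue field is transcendental over $Ev$. Then $(E(x),v)$ admits monomial uniformization.
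\end{Teo}

The valuations in the hypothesis have rank one, the same rational rank as $v$, and codimension $\codim v-1$. Hence the theorem can be used in an induction. Knaf and Kuhlmann treat in \cite{KK2} the case where $x$ is a limit of a pseudo Cauchy sequence of transcendental type in $E$, and they reach that case by enlarging $E$. In general the good approximations of $x$ generate defect extensions of $E$. Our proof does not analyze these extensions. It uses a translation $x\mapsto x+\lambda t$ which is too small to affect the given functions, but large enough to move the center of $v$ to a general point of the center of some $w$.

A \textbf{defectless ruling} of $(F,v)$ is a subfield $E(x)$ such that $E$ contains the image of $S$, the extension $E(x)|E$ is transcendental and valuation-algebraic, and $F|E(x)$ is finite and defectless. A transcendence basis $T$ of $F|K$ is \textbf{full} if it has a subset $T_0$ such that $v$ is an Abhyankar valuation on $K(T_0)$ and $F|K(T_0)$ is valuation-algebraic. Here is our answer to Problem \ref{problem}.

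\begin{Teo}\label{main3}
Let $K$ be an infinite perfect field and $n\geq 1$. Let $(F|K,v)$ range over the valued function fields of transcendence degree at most $n$ with $v$ trivial on $K$. Then the following conditions are equivalent:
\begin{description}
\item[(i)] every $(F|K,v)$ admits monomial uniformization;
\item[(ii)] every $(F|K,v)$ has a full transcendence basis $T$ with $F\subseteq K(T)^i$;
\item[(iii)] every $(F|K,v)$ has a full transcendence basis $T$ with $F|K(T)$ defectless;
\item[(iv)] every $(F|K,v)$ of rank one is Abhyankar or has a defectless ruling.
\end{description}
\end{Teo}

Conditions \textbf{(ii)}--\textbf{(iv)} mention no models and no finite sets of functions. In characteristic zero \textbf{(iii)} is automatic, so we also obtain a short proof of Zariski's theorem. The closest earlier results are due to Cutkosky and Mourtada \cite{CM} and San Saturnino \cite{Sat}. The former lower the multiplicity of a hypersurface which has a defectless linear projection. They assume embedded local uniformization in the dimension of $F$, and they need a new projection after each step. The latter assumes that a whole inductive family of extensions is defectless. Theorem \ref{main3} asks for one projection for each valuation and assumes no embedded result.

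If $v$ has rational rank one and $Fv|K$ is algebraic, then every transcendence basis is full. In rational rank one we can say more.

\begin{Teo}\label{main4}
If only valuations of rational rank one are admitted in Theorem \ref{main3}, then \textbf{(i)}--\textbf{(iv)} are still equivalent, and they are also equivalent to:
\begin{description}
\item[(v)] every $(F|K,v)$ admits local uniformization;
\item[(vi)] every $(F|K,v)$ has at least one regular local model of dimension $\codim v$.
\end{description}
\end{Teo}

Together with resolution of threefolds, our theorems give unconditional results in dimension four, with no restriction on the characteristic.

\begin{Teo}\label{main5}
Let $(F,v)$ be a valued function field over $S$ with $v$ of rational rank one. Then $(F,v)$ admits monomial uniformization in each of the following cases. In the first three, $S=K$ is an infinite field and $\trdeg F|K=4$.
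\begin{description}
\item[(a)] $F|K(T)$ is defectless for some transcendence basis $T$; for instance, $(F|K,v)$ is inertially generated.
\item[(b)] $v$ is centered at a smooth point of some model of $F|K$.
\item[(c)] $K$ is algebraically closed of characteristic $p>0$, and $v$ is centered at a point of multiplicity less than $p$ of some model of $F|K$.
\item[(d)] $S\subseteq F$ is a local domain of dimension $d\in\{1,2,3\}$ dominated by $v$, and $F$ is a finite defectless extension of a rational function field in $4-d$ variables over $\QF(S)$.
\end{description}
\end{Teo}

Case \textbf{(b)} is embedded local uniformization on smooth fourfolds for all valuations of rational rank one. These include all valuations of the largest possible transcendence defect. By Temkin's theorem \cite{Tem}, case \textbf{(b)} always applies after a finite purely inseparable extension of $K$ and $F$. Hence one such extension serves for all finite sets of functions simultaneously. Case \textbf{(d)} covers smooth schemes of relative dimension three over an excellent discrete valuation ring with infinite residue field.

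We do not prove that the conditions of Theorem \ref{main3} hold in positive characteristic, so local uniformization itself remains open. Our models are birational, but they are not constructed by blowing up regular centers. Remark \ref{limits} explains why we need infinite residue fields and full bases.

\section{Preliminaries}

We work in the situation (\ref{sit}), and we replace $S$ by its image in $F$ when convenient. Let $\SI$ be the center of $v$ on $S$. We write $\kappa(R)$ for the residue field of a local ring $R$. By the dimension formula (Theorem 15.6 of \cite{Mat}), every local model $R$ satisfies
\[
\dim R=\dim S_\SI+\trdeg F|\QF(S)-\trdeg \kappa(R)|\kappa(S_\SI).
\]
Any finite subset of $\VR_F$ lies in a local model. Hence
\begin{equation}\label{codim}
\codim v=\dim S_\SI+\trdeg F|\QF(S)-\trdeg Fv|\kappa(S_\SI)
\end{equation}
and
\begin{equation}\label{dim}
\dim R=\codim v+\trdeg Fv|\kappa(R).
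\end{equation}
The codimension is zero only for the trivial valuation, which obviously admits monomial uniformization.

The following facts about subrings of $F$ will be used without further mention. Being a ring of fractions is transitive. If $C\subseteq C'\subseteq D$ and $D$ is a ring of fractions of $C$, then it is one of $C'$. For two affine rings $C$ and $C'$ there are $c\in C$ and $c'\in C'$ with $C[1/c]=C'[1/c']$. Finally, an adapted pair stays adapted when $\by$ is extended to a regular system of parameters.

The next lemma is a form of Perron's algorithm (see \cite{Z}). We include the short proof.

\begin{Lema}\label{Perron}
Take a regular pair $(R,\by)$ and finitely many Laurent monomials in $\by$ of nonnegative value. Then there is a regular pair $(R',\by')$ such that $R'$ contains $R$ and the given monomials, $R'[1/\by']$ is a ring of fractions of $R[1/\by]$, and the values $vy_i'$ are rationally independent.

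Likewise, any finitely many nonnegative elements of a finitely generated ordered abelian group lie in the monoid generated by a basis of positive elements.
\end{Lema}

\begin{proof}
Take $i\neq j$ with $vy_i\leq vy_j$. Localize $R[y_j/y_i]$ at the center of $v$ and replace $y_j$ by $y_j/y_i$, omitting it if it is a unit. The quotient of $R[y_j/y_i]$ by the $y_k$ with $k\neq j$ is a polynomial ring over $R/(\by)$ in the class of $y_j/y_i$. So we obtain a regular pair $(R',\by')$, and $R'[1/\by']$ is a ring of fractions of $R[1/\by]$.

Suppose that $\alpha\in\Z^r$ has largest entry $P>0$ and smallest entry $-N<0$. Apply this operation to two indices at which these entries occur. In the exponent vector of $\by^\alpha$, one of the two entries is replaced by $P-N$, or both are merged into the single entry $P-N$. We have $-N<P-N<P$. Hence either $P+N$ drops, or the number of entries equal to $P$ or $-N$ drops. After finitely many steps no two entries have opposite signs. If $v\by^\alpha\geq 0$, then the entries are now nonnegative, and $\by^\alpha\in R'$. We treat the given monomials in turn.

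If $\alpha\neq 0$ and $v\by^\alpha=0$, then the final exponent vector is zero. A step without omission changes exponents by an invertible matrix, so some parameter was omitted. Repeating this, we reach independent values. The last assertion follows by performing the same operations on a basis of positive elements.
\end{proof}

\begin{Lema}\label{mono}
Assume that $(F,v)$ admits monomial uniformization. Take an affine ring $C$ and a finite set $Z\subseteq F^\times$. Then there is a regular pair $(R,\by)$ adapted to $C$ such that $\dim R=\codim v$, the values $vy_i$ are rationally independent, $Z\cap\VR_F\subseteq R$, and every element of $Z$ is a unit of $R$ times a Laurent monomial in $\by$.
\end{Lema}

\begin{proof}
Add to $Z$ lifts of a transcendence basis of $Fv|\kappa(S_\SI)$. Choose $c\in C$ such that $Z$ consists of units of $C[1/c]$, and take a pair adapted to $C[1/c]$. As the $y_i$ are prime elements, each unit of $R[1/\by]$ is a unit of $R$ times a Laurent monomial. Now apply Lemma \ref{Perron} and (\ref{dim}).
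\end{proof}

\begin{Lema}\label{spread}
Let $(R,\by)$ be adapted to $C$, where $\by$ generates the maximal ideal of $R$. Write $R=B_\PI$ for an affine ring $B$ containing $\by$. Then there is $a\in B\setminus\PI$ such that $\PI B[1/a]$ is generated by $\by$ and $B[1/a][1/\by]$ is a ring of fractions of $C$. Every multiple of $a$ in $B\setminus\PI$ has the same properties.
\end{Lema}

\begin{proof}
The first property can be achieved because $\PI$ is finitely generated. Write $R[1/\by]=N^{-1}C$ and choose $g\in N$ with $B[1/\by]\subseteq C[1/g]$. For a suitable $a$, the finitely generated algebra $C[1/g]$ lies in $B[1/a][1/\by]$. The latter is then a ring of fractions of $C[1/g]$, hence of $C$.
\end{proof}

\begin{Prop}\label{three}
If $\codim v\leq 3$, then $(F,v)$ admits monomial uniformization.
\end{Prop}

\begin{proof}
By Theorem 1.1 of \cite{CP}, every reduced separated quasi-excellent Noetherian scheme of dimension at most three admits a proper birational morphism from a regular scheme. Hence $v$ has a regular local model $R_0=B_\PI$ of dimension at most three. Given $C$, choose $g\in B$ such that $B[1/g]$ is a ring of fractions of $C$.

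A closed subset of dimension at most two of an excellent regular scheme, if nowhere dense, can be turned into a simple normal crossings divisor by blowing up regular centers lying over it (Theorem 1.4 and Corollary 1.5 of \cite{CJS}). Apply this to $V(g)\subseteq\Spec R_0$, and let $R_0\subseteq\ldots\subseteq R_m$ be the local rings at the centers of $v$. Then $R_m[1/g]=R_m[1/\by]$ for a regular pair $(R_m,\by)$. Each $R_{i+1}$ is a localization of $R_i[I/b]$ for an ideal $I$ containing $g$ and $b$. Since $1/b=(g/b)/g$, we have
\[
R_i[I/b]\subseteq R_i[1/bg]\subseteq R_{i+1}[1/g].
\]
So $R_{i+1}[1/g]$ is a ring of fractions of $R_i[1/g]$, and $(R_m,\by)$ is adapted to $C$.
\end{proof}

We also need the reduction to rank one for our notion of uniformization. The argument follows Novacoski and Spivakovsky \cite{NS}.

\begin{Prop}\label{comp}
Assume that $v$ is the composite of nontrivial valuations $v_1$ on $F$ and $\overline v$ on $Fv_1$. Assume that $(F,v_1)$ admits monomial uniformization, and that so does $(k,\overline v)$ for every subfield $k\subseteq Fv_1$ which is finitely generated over the image of $S$ and over which $Fv_1$ is algebraic. Then $(F,v)$ admits monomial uniformization. The valuations in the hypothesis have smaller codimension than $v$.
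\end{Prop}

\begin{proof}
As $S$ is catenary, (\ref{codim}) gives $\codim v=\codim v_1+\codim \overline v|_k$. Both terms are positive, which proves the last assertion.

Take an affine ring $C$. Let $(R_1,\by)$ be a regular pair for $v_1$ adapted to $C$, where $\by=(y_1,\ldots,y_s)$ generates the maximal ideal $\MI_1$ and $s=\codim v_1$. By (\ref{dim}), $Fv_1$ is algebraic over $k=\kappa(R_1)$. An element of $R_1\setminus\VR_F$ is a unit of $R_1$ whose inverse lies in $\VR_F$. So we can write $R_1=(B_0)_\PI$ for an affine ring $B_0\subseteq\VR_F$ containing $\by$. Take $a\in B_0\setminus \PI$ as in Lemma \ref{spread}. Bars will denote images in $k$.

Let $(\overline R,\overline\bu)$ be a regular pair for $(k,\overline v)$ adapted to $\overline B_0[1/\overline a]$, such that $\overline B_0\subseteq\overline R$ and $\overline\bu=(\overline u_1,\ldots,\overline u_r)$ generates the maximal ideal. There are $g,c_1,\ldots,c_l\in B_0$ such that $\overline g$ is a unit of $\overline R[1/\overline\bu]$, the ring $\overline R$ is a localization of $\overline B_0[\overline c_1/\overline g,\ldots,\overline c_l/\overline g]$, and $\overline u_i=\overline c_i/\overline g$ for $i\leq r$. Replace $a$ by $ag$. Then $\overline a$ is a unit of $\overline R$ times a monomial $\overline\bu^\alpha$. Set $u_i=c_i/g$ for $i\leq r$ and
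\[
B=B_0[c_1/g,\ldots,c_l/g]\subseteq B_0[1/a]\cap\VR_F,\qquad \QI=B\cap\MI_1.
\]
By the choice of $a$, there is $N$ with $a^N\QI\subseteq(\by)B$. Put
\[
z_j=\frac{y_j}{a^N\bu^\alpha}\in\MI_1,\qquad B'=B[\bz]\subseteq R_1\cap\VR_F.
\]
Then $\QI\subseteq \bu^\alpha(\bz)B'$. Since $B'=B+(\bz)B'$, we obtain $B'\cap\MI_1=(\bz)B'$.

Let $R$ be the localization of $B'$ at the center of $v$. Then $R/(\bz)=\overline R$, and the localization of $R$ at the prime ideal $(\bz)$ is $R_1$. So $\dim R\geq r+s$, and $R$ is regular with parameters $\bu,\bz$. There are $b_1,b_2\in B$, units in $R$, with $b_1a-b_2\bu^\alpha\in\QI\subseteq\bu^\alpha(\bz)R$. Hence $a$ is a unit of $R$ times $\bu^\alpha$. It follows that
\[
B'\subseteq B_0[1/(ac_1\cdots c_r)][1/\by]\subseteq R[1/\bu][1/\bz].
\]
The last ring is a ring of fractions of the first, hence of the second, hence of $C$.
\end{proof}

\section{Defectless Extensions}

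Take a finite extension $(F|L,v)$ of valued function fields over $S$. Choose elements $m_1=1,m_2,\ldots,m_e\in F^\times$ whose values represent $vF/vL$, and $u_1=1,u_2,\ldots,u_f\in\VR_F$ whose residues form a basis of $Fv|Lv$. For all $c_{ik}\in L^h$ we have
\begin{equation}\label{basis}
v\Big(\sum_{i,k}c_{ik}m_iu_k\Big)=\min_{i,k}v(c_{ik}m_i).
\end{equation}
We first treat the case where the $m_iu_k$ form a basis of $F|L$. The coordinates of the products of two basis elements will be called the structure constants.

\begin{Lema}\label{uni}
Assume that $[F:L]=ef$. Let $(R,\by)$ be a regular pair for $(L,v)$ such that $vy_1,\ldots,vy_r$ are rationally independent and every nonzero structure constant is a unit of $R$ times a Laurent monomial in $\by$. Then there is a finite set $G\subseteq\VR_F$ of elements of the form $m_iu_k\by^\beta$, $\beta\in\Z^r$, with the following properties. The localization $R'$ of $R[G]$ at the center of $v$ forms a regular pair for $(F,v)$ with suitable $z_1,\ldots,z_r\in G$. Up to units of $R'$, each $y_i$ is a monomial in $\bz$ and each $z_j^e$ is a Laurent monomial in $\by$.
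\end{Lema}

\begin{proof}
Let $\Lambda_0$ be the group generated by the $vy_i$, and let $\Lambda$ be the union of the $e$ distinct cosets $vm_i+\Lambda_0$. To each nonzero term $cm_{i'}u_{k'}$ in the expansion of a product $m_iu_k\cdot m_ju_l$ attach the element
\[
\nu=v(cm_{i'})-v(m_im_j).
\]
By (\ref{basis}), all $\nu$ are nonnegative, and each product has a term with $\nu=0$. Hence $\Lambda$ is closed under addition. As $\Lambda/\Lambda_0$ is finite, $\Lambda$ is a group. It is free of rank $r$ and contains all $\nu$. By Lemma \ref{Perron} it has a basis $\lambda_1,\ldots,\lambda_r$ of positive elements such that the monoid $\sigma$ which they generate contains all $\nu$ and all $vy_i$.

For $\lambda\in\Lambda$, let $\mu_\lambda$ be the unique element of the form $m_i\by^\beta$ with value $\lambda$, and set
\[
I_\lambda=\sum_{\lambda'\in\lambda+\sigma}\ \sum_{k=1}^f R\,\mu_{\lambda'}u_k.
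\]
A product $\mu_\lambda u_k\cdot\mu_{\lambda'}u_l$ is an $R$-linear combination of elements $\mu_{\lambda+\lambda'+\nu}u_{k'}$. Therefore $I_\lambda I_{\lambda'}\subseteq I_{\lambda+\lambda'}$, and $B=I_0$ is an $R$-subalgebra of $\VR_F$. Since $e\lambda_j\in\Lambda_0$, we have $\mu_{\lambda+e\lambda_j}=\mu_\lambda\mu_{e\lambda_j}$. So $B=R[G]$, where $G$ consists of the $\mu_\lambda u_k$ with $\lambda=\sum n_j\lambda_j$ and $0\leq n_j\leq e$. The quotient field of $B$ is $F$, because $\sigma$ meets every coset of $\Lambda_0$ in $\Lambda$.

The element $\mu_\lambda\mu_{-\lambda}$ lies in $B$ and has value zero, so it is a unit of $R'$. As $I_\lambda\mu_{-\lambda}\subseteq B$, we obtain
\begin{equation}\label{princ}
I_\lambda\subseteq\mu_\lambda R'.
\end{equation}
Put $z_j=\mu_{\lambda_j}$. If $\lambda=\sum n_j\lambda_j\in\sigma$, then $\prod z_j^{n_j}$ lies in $I_\lambda$ and has value $\lambda$. By (\ref{princ}) it is a unit times $\mu_\lambda$. Taking $\lambda=vy_i$ and $\lambda=e\lambda_j$ gives the last assertion.

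We have $B=\sum_k Ru_k+\sum_j I_{\lambda_j}$. By (\ref{basis}), the center of $v$ on $B$ is generated by the $I_{\lambda_j}$ and the maximal ideal of $R$. Hence the maximal ideal of $R'$ is generated by $z_1,\ldots,z_r$ and the $\dim R-r$ remaining parameters of $R$. The extension $\kappa(R')|\kappa(R)$ is algebraic, so $\dim R'=\dim R$ by the dimension formula. Thus $(R',\bz)$ is a regular pair.
\end{proof}

Henselian elements reduce the general case to this one.

\begin{proof}[Proof of Theorem \ref{main1}]
By assumption, the $m_iu_k$ form a basis of $F^h|L^h$. Choose a finite extension $L_1\subseteq L^h$ of $L$ which contains the structure constants and the coordinates of the elements of an $L$-basis of $F$. Then the $m_iu_k$ form a basis of $F_1=F.L_1$ over $L_1$, and $L_1|L$ and $F_1|F$ are immediate.

By Theorems 1.2 and 1.3 of \cite{KN}, we have $L_1=L(\eta)$, where the monic minimal polynomial $h$ of $\eta$ lies in $\VR_L[X]$, $vh'(\eta)=0$, and $\VR_{L_1}$ is the localization of $\VR_L[\eta]$ at the center of $v$. So each nonzero structure constant can be written as
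\[
c\cdot a(\eta)/b(\eta)\quad\mbox{with }c\in L^\times,\ a,b\in\VR_L[X]\mbox{ and }va(\eta)=vb(\eta)=0.
\]

Let $C$ be an affine ring of $F$. We choose an affine ring $C_0$ of $L$ whose integral closure $C_0^*$ in $F$ contains all $m_iu_k$ and is a ring of fractions of $C$. To find it, start with any affine ring $A$ of $L$. Its integral closure $A^*$ in $F$ is an affine ring, by excellence. Some $A^*[1/g]$ contains the $m_iu_k$ and is a ring of fractions of $C$. Take $C_0=A[1/g_0]$, where $g_0\in A$ is a nonzero multiple of $g$ in $A^*$.

By Lemma \ref{mono}, there is a regular pair $(R,\by)$ adapted to $C_0$, with independent values, such that $R$ contains the coefficients of $h$ and of all $a$ and $b$, and each $c$ is a unit times a Laurent monomial. Let $R_1$ be the localization of $R[\eta]=R[X]/(h)$ at the center of $v$. It is local-\'etale over $R$, so $(R_1,\by)$ is a regular pair for $L_1$. Lemma \ref{uni} applied to $F_1|L_1$ gives a set $G$ and a regular pair $(R_1',\bz)$ for $F_1$. Observe that $G\subseteq F$.

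Let $R'$ be the localization, at the center of $v$, of the integral closure of $R[G]$ in $F$. It is a normal local model of $F$. Since $R_1'$ is normal, it contains $R'$, and it is then the localization of $R'[\eta]$ at the center of $v$. The minimal polynomial $h_1$ of $\eta$ over $F$ lies in $R'[X]$ and divides $h$ there. So $vh_1'(\eta)=0$, and $R_1'$ is local-\'etale over $R'$. Therefore $R'$ and $R'/(\bz)$ are regular, of the same dimensions as $R_1'$ and $R_1'/(\bz)$. This shows that $(R',\bz)$ is a regular pair.

By faithful flatness, $R_1'\cap F=R'$. So the last assertion of Lemma \ref{uni} gives $R'[1/\bz]=R'[1/\by]$. Write $R[1/\by]=N^{-1}C_0$. Then $G\subseteq N^{-1}C_0^*$, so the integral closure of $R[G][1/\by]$ in $F$ is $N^{-1}C_0^*$. Hence $R'[1/\bz]$ is a ring of fractions of $C_0^*$, and thus of $C$.
\end{proof}

\section{Rulings}

In this section we prove Theorem \ref{main2}. Write $F=E(x)$ and view $vF$ as a subgroup of $\R$. The group $vE$ is nonzero, so it is either dense in $\R$ or cyclic. Every affine ring of $F$ has a ring of fractions of the form
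\begin{equation}\label{Axf}
A[x,1/f],\qquad\mbox{$A$ an affine ring of $E$,}\quad 0\neq f\in A[x].
\end{equation}
So it is enough to find pairs adapted to these rings. In doing so we may invert finitely many nonzero elements of $A$.

For $t\in E^\times$ and $g\in E[x]$, define $g_j\in E[x]$ and $w_t(g)$ by
\[
g(x+tY)=\sum_{j\geq 0}g_jY^j,\qquad w_t(g)=\min_j vg_j.
\]
Thus $w_t$ is the valuation on $F$ induced from the Gauss extension of $v$ to $F(Y)$ by the embedding $x\mapsto x+tY$ over $E$. It extends $v|_E$. For $\lambda\in S$, let $\tau_\lambda$ be the automorphism of $F|E$ with $\tau_\lambda(x)=x+\lambda t$.

\begin{Lema}\label{general}
For every finite set $Z\subseteq F^\times$ there is $\lambda\in S$ such that $v(\tau_\lambda g)=w_t(g)$ for all $g\in Z$.
\end{Lema}

\begin{proof}
We may assume that $Z\subseteq E[x]$. Take $g\in Z$ and an index $k$ with $vg_k=w_t(g)$. Then $\tau_\lambda g=g_k\sum_j(g_j/g_k)\lambda^j$. So $v(\tau_\lambda g)=w_t(g)$ unless $\lambda v$ is a root of the nonzero polynomial $\sum_j(g_j/g_k)v\cdot Y^j$ over $Fv$. The image of $S$ in $Fv$ is infinite, so we can avoid these finitely many roots.
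\end{proof}

\begin{Lema}\label{radius}
Assume that $vE$ is dense in $\R$, and take $0\neq f\in E[x]$. Then there is $t\in E^\times$ such that $Fw_t$ is transcendental over $Ev$ and $w_t(f_j/f)>0$ for all $j\geq 1$.
\end{Lema}

\begin{proof}
Extend $v$ to $\widetilde E(x)$, where $\widetilde E$ is the algebraic closure of $E$. The extension $\widetilde E(x)|\widetilde E$ is valuation-algebraic, hence immediate. Therefore the set $\{v(x-a)\mid a\in\widetilde E\}$ has no largest element. Since $vE$ is dense, we can choose $a\in\widetilde E$ and $t\in E^\times$ with
\[
v(x-b)<vt<v(x-a)\quad\mbox{for all roots $b\in\widetilde E$ of $f$.}
\]
Define $w_t$ on $\widetilde E(x)$ by the same formula. The element $(x-a)/t$ is sent to $Y+(x-a)/t$, whose residue is that of $Y$. So the residue field of $w_t$ on $\widetilde E(x)$ is transcendental over $Ev$. As $\widetilde E(x)|F$ is algebraic, the same holds for $Fw_t$.

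Counting the roots $b$ with their multiplicities, we have
\[
\sum_j\frac{f_j}{f}\,Y^j=\prod_b\Big(1+\frac{t}{x-b}\,Y\Big).
\]
Since $w_t(x-b)=\min\{v(x-b),vt\}<vt$, each $t/(x-b)$ has positive value under $w_t$. Hence so has each $f_j/f$ with $j\geq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} when $vE$ is dense]
Take $A$ and $f$ as in (\ref{Axf}), choose $t$ as in Lemma \ref{radius}, and set $w=w_t$. We may assume that $t\in A$. Then every $\tau_\lambda$ maps $A[x]$ onto itself.

By hypothesis, $(F,w)$ admits monomial uniformization. So there is a regular pair $(B_\PI,\by)$ for $w$ adapted to $A[x,1/f]$, where $\by=(y_1,\ldots,y_s)$ is a regular system of parameters and the affine ring $B$ contains $\by$ and all $f_j/f$. After inverting an element of $B\setminus\PI$, we may assume that
\begin{equation}\label{three-cond}
\left\{\begin{array}{l}
\PI=(\by)B,\\
B[1/\by]\mbox{ is a ring of fractions of }A[x,1/f],\\
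B/\PI\mbox{ is a regular ring.}
\end{array}\right.
\end{equation}
The first two conditions come from Lemma \ref{spread}. The third can be achieved because the regular locus of an excellent domain is open and nonempty.

By Lemma \ref{general}, there is $\lambda\in S$ such that the valuation $v'=v\circ\tau_\lambda$ agrees with $w$ on the $y_i$ and on a finite set of generators of $B$. Then $v'$ has a center $\NI$ on $B$, and $\NI\supseteq\PI$. The ring $B_\NI/(\by)$ is regular, and $(\by)$ is a prime ideal of height $s$. Hence $B_\NI$ is regular, and $(B_\NI,\by)$ is a regular pair for $v'$.

The ring $B_\NI[1/\by]$ is a ring of fractions of $A[x]$ in which $f$ is a unit. For $j\geq 1$ we have $f_j/f\in\PI\subseteq\NI$. Therefore
\[
\tau_\lambda^{-1}(f)=f\cdot\Big(1+\sum_{j\geq 1}(-\lambda)^j\,\frac{f_j}{f}\Big)
\]
is also a unit of $B_\NI[1/\by]$.

Now apply $\tau_\lambda$. Since $v'=v\circ\tau_\lambda$, the ring $R=\tau_\lambda(B_\NI)$ and the elements $z_i=\tau_\lambda(y_i)$ form a regular pair for $v$. The ring $R[1/\bz]$ is a ring of fractions of $\tau_\lambda(A[x])=A[x]$ in which $f$ is a unit. So $(R,\bz)$ is adapted to $A[x,1/f]$.
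\end{proof}

If $vE$ is cyclic, then there may be no suitable $t$. In this case $\VR_E$ is Noetherian, and we can use quadratic transforms instead.

\begin{proof}[Proof of Theorem \ref{main2} when $vE$ is cyclic]
Let $\pi$ be a prime element of $\VR_E$. After multiplying $x$ by a power of $\pi$, we may assume that $vx>0$. Take $A$ and $f$ as in (\ref{Axf}).

The valuation $v$ dominates the two-dimensional regular local ring $Q_0=\VR_E[x]_{(\pi,x)}$, and $Fv$ is algebraic over $\kappa(Q_0)=Ev$. By Lemma 12 of \cite{Ab}, the successive quadratic transforms $Q_0\subseteq Q_1\subseteq\ldots$ along $v$ are two-dimensional regular local rings whose union is $\VR_F$. Choose $Q=Q_n$ so large that it contains $\pi^Nf$ and $\pi^N/f$ for some $N$. Then $f$ is a unit of $Q[1/\pi]$. Quadratic transforms preserve normal crossings, so $\pi$ is a unit times a monomial in regular parameters $u_1,u_2$ of $Q$. Since $\pi$ lies in every ideal that was blown up, $Q[1/\pi]$ is a ring of fractions of $E[x]$, as in the proof of Proposition \ref{three}.

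Write $Q$ as the localization of $\VR_E[g_1,\ldots,g_l]$ at the center of $v$, with $x,u_1,u_2$ among the $g_i$. There is $h\in A[x]$ which is a unit of $Q[1/\pi]$ and satisfies $hg_i\in A[x]$ for all $i$. Choose $P_1,\ldots,P_m\in\VR_E[X_1,\ldots,X_l]$ whose reductions generate the kernel of the map
\[
Ev[X_1,\ldots,X_l]\longrightarrow Fv,\qquad X_i\mapsto g_iv.
\]
Then $P_j(g)\in(u_1,u_2)Q$ for all $j$.

Apply Lemma \ref{mono} to $(E,v)$, the affine ring $A$ and a finite set containing $\pi$. As $vE=\Z\, v\pi$, the resulting pair can be taken to be $(R_0,\pi)$, and $R_0$ can be made to contain any given finite subset of $\VR_E$. Let $R$ be the localization of $R_0[g_1,\ldots,g_l]$ at the center of $v$. Then $R$ can be made to contain any given finite subset of $Q$. So we may assume that the coefficients of the $P_j$ lie in $R_0$, that $P_j(g)\in(u_1,u_2)R$, that $\pi$ is a unit of $R$ times a monomial in $u_1,u_2$, and that $f$ and $h$ are units of $R[1/\pi]$.

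Let $\pi,y_1,\ldots,y_s$ be a regular system of parameters of $R_0$. The ring $Ev[X_1,\ldots,X_l]$ is faithfully flat over $\kappa(R_0)[X_1,\ldots,X_l]$. Hence the reductions of the $P_j$ also generate the kernel of $\kappa(R_0)[X_1,\ldots,X_l]\to Fv$. So the maximal ideal of $R$ is generated by $\pi$, the $y_i$ and the $P_j(g)$, and therefore by $u_1,u_2,y_1,\ldots,y_s$. The dimension formula gives $\dim R=\dim R_0+1=s+2$. Thus $R$ is regular with these parameters.

Let $\bu$ consist of those $u_i$ which divide $\pi$. Then
\[
R_0[g_1,\ldots,g_l]\subseteq R_0[1/\pi][x,1/fh]\subseteq R[1/\pi]=R[1/\bu].
\]
The ring in the middle is a ring of fractions of $A[x,1/f]$. Hence so is $R[1/\bu]$.
\end{proof}

\begin{Obs}\label{limits}
The residue fields of $S$ need to be infinite only in Lemma \ref{general}. The assumption that $E(x)|E$ is valuation-algebraic is essential for Lemma \ref{radius}. If $v(x-a)$ attains its maximum at some $a\in\widetilde E$, then that lemma fails for the minimal polynomial of $a$. This is why Theorem \ref{main3} requires full bases, and why Theorems \ref{main4} and \ref{main5} are stated for rational rank one.
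\end{Obs}

\section{Local Uniformization}

Theorems \ref{main1} and \ref{main2} together show that a valued function field of rank one with a defectless ruling $E(x)$ admits monomial uniformization as soon as certain valuations on $E$ and $E(x)$ do. These have rank one and the same rational rank as $v$. By (\ref{codim}), their codimension is $\codim v-1$. We need two further facts, which are variants of results in \cite{KK1} and \cite{KK2}.

\begin{Lema}\label{Abh}
Let $S=K$ be a field. If $v$ is an Abhyankar valuation of $F|K$, then $(F,v)$ admits monomial uniformization.
\end{Lema}

\begin{proof}
Choose a transcendence basis $\theta_1,\ldots,\theta_s,y_1,\ldots,y_r$ such that the residues of the $\theta_i$ are algebraically independent over $K$ and the $vy_i$ are positive and rationally independent. Let $L=K(\theta,\by)$. By the Generalized Stability Theorem \cite{K2}, every finite extension of $(L,v)$ is defectless. So by Theorem \ref{main1} it is enough to treat $L$.

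We start from the regular pair $(K(\theta)[\by]_{(\by)},\by)$, which is adapted to $K[\theta,\by]$. Take $0\neq f=\sum c_\alpha(\theta)\by^\alpha\in K[\theta,\by]$. The monomials which occur in $f$ have distinct values; let $\by^\beta$ have the least. Apply Lemma \ref{Perron} to the quotients $\by^{\alpha-\beta}$. Then $f/\by^\beta$ is a unit of $R'$, so the new pair is adapted to $K[\theta,\by,1/f]$.
\end{proof}

\begin{Lema}\label{etale}
Let $S=K$ be a field and $T\subseteq\VR_F$ a transcendence basis of $F|K$. Let $R_0$ be the localization of $K[T]$ at the center of $v$. If some local model $R$ of $F$ is local-\'etale over $R_0$, then $F\subseteq K(T)^i$.
\end{Lema}

\begin{proof}
By the local structure of \'etale algebras, $R$ is a localization of $R_0[\eta]$, where $\eta$ is a root of a monic $h\in R_0[X]$ with $vh'(\eta)=0$. The field $K(T)^i$ is henselian with separably closed residue field. So it contains a root of $h$ whose residue is the simple root $\eta v$ of the reduction of $h$. This root must be $\eta$.
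\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
\textbf{(i)} $\Lra$ \textbf{(ii)}: Apply Lemma \ref{mono} to a set $Z$ whose values span $\Q\otimes vF$. We obtain a regular pair $(R,\by)$ such that the $vy_i$ form a basis of $\Q\otimes vF$ and $Fv|\kappa(R)$ is algebraic. Since $K$ is perfect, $\kappa(R)|K$ has a separating transcendence basis. Let $\theta$ be a family of lifts of it to $R$, and let $T$ consist of $\theta$ and a regular system of parameters extending $\by$.

The set $T$ has $\trdeg F|K$ elements, and $R$ is unramified over $K[T]$. So $T$ is a transcendence basis, and $R$ is local-\'etale over the regular ring $R_0$ of Lemma \ref{etale}. Hence $F\subseteq K(T)^i$. The subset $T_0$ consisting of $\theta$ and $\by$ shows that $T$ is full.

\textbf{(ii)} $\Lra$ \textbf{(iii)}: Finite inertial extensions are defectless.

\textbf{(iii)} $\Lra$ \textbf{(iv)}: If $v$ is not Abhyankar, then $T_0\neq T$. Take $x\in T\setminus T_0$ and $E=K(T\setminus\{x\})$. Then $E(x)$ is a defectless ruling.

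\textbf{(iv)} $\Lra$ \textbf{(i)}: We use induction on $\codim v$, the case of the trivial valuation being clear. If $v$ has rank greater than one, we apply Proposition \ref{comp}. If $v$ is Abhyankar, we apply Lemma \ref{Abh}. Otherwise $v$ has rank one and there is a defectless ruling $E(x)$. By induction and Theorem \ref{main2}, $(E(x),v)$ admits monomial uniformization. By Theorem \ref{main1}, so does $(F,v)$. All fields used here have transcendence degree at most $n$ over $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
A valuation of rational rank one has rank one, and the valuations in the hypothesis of Theorem \ref{main2} again have rational rank one. So the previous proof stays within this class, and \textbf{(i)}--\textbf{(iv)} are equivalent.

Lemma \ref{mono} gives \textbf{(i)} $\Lra$ \textbf{(v)}. For \textbf{(v)} $\Lra$ \textbf{(vi)}, take a regular local model containing lifts of a transcendence basis of $Fv|K$, and use (\ref{dim}). For \textbf{(vi)} $\Lra$ \textbf{(ii)}, let $R$ be a regular local model of dimension $\codim v$, and let $y$ be any regular parameter. Then $vy$ is a basis of $\Q\otimes vF$, and $Fv|\kappa(R)$ is algebraic. So the proof of \textbf{(i)} $\Lra$ \textbf{(ii)} applies to the pair $(R,y)$.
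\end{proof}

\begin{proof}[Proof of Theorem \ref{main5}]
In all cases $\codim v\leq 4$. By Proposition \ref{three} we may assume that $\codim v=4$, that is, $Fv$ is algebraic over the residue field of $S$. By the same proposition and Theorems \ref{main1} and \ref{main2}, it is enough to find a defectless ruling.

\textbf{(a)} and \textbf{(d)}: Write the given rational function field as $E(x)$, where $x$ is its last variable. The valuation $v$ is nontrivial on $E$. In case \textbf{(a)} this holds because $Fv|K$ is algebraic, and in case \textbf{(d)} because $v$ dominates $S$ and $d\geq 1$. Since $v$ has rational rank one, $vF/vE$ is a torsion group. Also, $Fv|Ev$ is algebraic. So $E(x)$ is a defectless ruling.

\textbf{(b)}: A smooth point has a neighborhood which is \'etale over affine space. By Lemma \ref{etale}, we are in case \textbf{(a)}.

\textbf{(c)}: The center of $v$ is a closed point. Let $R$ be its local ring and $m<p$ its multiplicity. Choose a system of parameters $T$ which generates a reduction of the maximal ideal, and set $R_0=K[T]_{(T)}$. The henselization $R^h$ is a finite $R_0^h$-module. Its rank is the multiplicity of the ideal $(T)R$, which is $m$ (see Section 14 of \cite{Mat}). The local map $R^h\to\VR_{F^h}$ embeds $R_0^h$ in $K(T)^h$, and its image spans $F^h=F.K(T)^h$ over $K(T)^h$. Hence
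\[
[F^h:K(T)^h]\leq m<p.
\]
By the Lemma of Ostrowski, the defect is a power of $p$ dividing this degree. So $F|K(T)$ is defectless, and we are again in case \textbf{(a)}.
\end{proof}

\end{document}
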